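\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\ex{\mathbf E}
\def\pr{\mathbf P}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\one{\mathbf 1}
\def\be{\beta}
\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\W{\mathcal W}
\def\cH{\mathcal H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Dev}{Dev}

\begin{document}

\title[Higher-dimensional Young diagrams]{Asymptotic enumeration of higher-dimensional Young diagrams and the joint distribution of their extremities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Young diagram, solid partition, enumeration, limit shape, longest beams, Gumbel distribution}
\subjclass[2020]{05A16, 05A17, 11P82, 60C05, 60G70, 82B24}

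\begin{abstract}
A $D$-dimensional Young diagram is a finite pile of unit cubes packed into the corner of an orthant. For $D=2,3$ the asymptotic theory rests on the product formulas of Euler and MacMahon. For $D\ge4$ no such formula is known. We prove, for every $D$, that the number $p_D(n)$ of diagrams with $n$ cubes satisfies $\log p_D(n)\sim\alpha_Dn^{1-1/D}$ for a constant $\alpha_D$, and that the uniformly random diagram has a limit shape. We then find the joint limit law of the extremities. If a diagram $\La$ is chosen with probability proportional to $e^{-\be|\La|}$ and $\be\to0$, then its longest beams in the $D$ coordinate directions, centered and scaled, converge to $D$ independent Poisson processes. The centering is determined by the limit shape.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\N=\{0,1,\dots\}$, fix $D\ge2$, and put $d=D-1$. A $D$-dimensional {\it Young diagram\/} is a finite down-set $\La$ of $\N^D$ in the coordinatewise order. We picture a cell $z\in\La$ as the cube $z+[0,1)^D$, and write $p_D(n)$ for the number of diagrams with $n$ cells. For $D=2,3,4$ these are the ordinary, plane and solid partitions of $n$. A {\it beam\/} is the set of cells of $\La$ on a line parallel to an axis. Let
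\[
L^{(i)}_1\ge L^{(i)}_2\ge\cdots
\]
be the lengths of the beams parallel to the $i$-th axis. Besides the uniform distribution on diagrams with $n$ cells, we consider the {\it Boltzmann\/} distribution
\[
\pr(\La)=\frac{e^{-\be|\La|}}{Z_D(\be)},\qquad Z_D(\be)=\sum_{n\ge0}p_D(n)e^{-\be n}.
\]

For $D=2$, Hardy and Ramanujan \cite{HR} found the asymptotics of $p_2(n)$, and the limit shape is classical, see Vershik \cite{Ver}. Erd\H os and Lehner \cite{EL} obtained the limit law of the largest part, and Fristedt \cite{Fri} that of many largest parts. Pittel \cite{Pit16} proved that the $n^{1/4-\eps}$ tallest columns and the $n^{1/4-\eps}$ longest rows are jointly close in total variation to the variables
\begin{equation}\label{pittel}
\left\lceil\frac1\be\log\frac{\be^{-1}}{S^{(i)}_j}\right\rceil,\qquad
S^{(i)}_j:=\mathcal E^{(i)}_1+\dots+\mathcal E^{(i)}_j,\qquad i=1,2.
\end{equation}
Here $\be=\pi/\sqrt{6n}$, and the $\mathcal E^{(i)}_j$ are independent exponentials with mean $1$. He deduced a bound for the fraction of graphical partitions, since improved by Melczer, Michelen and Mukherjee \cite{MMM}.

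For $D=3$, the enumeration is due to Wright \cite{Wri}, and the limit shape to Cerf and Kenyon \cite{CK} and Okounkov and Reshetikhin \cite{OR}. The three-dimensional counterpart of \eqref{pittel} was found by Pittel \cite{Pit05}; see also Mutafchiev \cite{Mut}.

All this work depends on exact formulas. MacMahon conjectured a product formula for every $D$, but Atkin, Bratley, Macdonald and McKay \cite{ABMM} showed that it fails for $D\ge4$. Bhatia, Prasad and Arora \cite{BPA} determined the order of magnitude of $\log p_D(n)$. We will use their upper bound, in the form
\begin{equation}\label{bpa}
\sum_{j\le n}p_D(j)\le\exp\bigl(Cn^{1-1/D}\bigr),\qquad C=C(D).
\end{equation}
Oganesyan \cite{Oga} and Yeliussizov \cite{Yel} gave better constants in the upper and lower bounds. For solid partitions, the presumed limit of $n^{-3/4}\log p_4(n)$ was estimated by simulation as $1.79$ in \cite{MR} and as $1.822$ in \cite{DG}. To our knowledge, the existence of this limit, the existence of a limit shape, and the law of the extremities have been open for every $D\ge4$.

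We address all three. In Section 2 we construct a down-set $\W\subset\R_+^D$ whose complement in $\R_+^D$ is convex, and whose volume $\omega_D$ is positive and finite. Our first result (Theorem \ref{enum}) is that
\begin{equation}\label{main1}
\log p_D(n)=\bigl(D\,\omega_D^{1/D}+o(1)\bigr)\,n^{1-1/D}.
\end{equation}
The second (Theorem \ref{shape}) is that the uniformly random diagram with $n$ cells, scaled to volume $\omega_D$, converges to $\W$. The main result (Theorem \ref{extreme}) is that, for the Boltzmann diagram, every fixed $k$, and $\be\to0$,
\begin{equation}\label{main2}
\left(\be L^{(i)}_j-\log\frac{\kappa_D}{\be^{D-1}}\right)_{i\le D,\ j\le k}
\Longrightarrow\ \bigl(-\log S^{(i)}_j\bigr)_{i\le D,\ j\le k}.
\end{equation}
The $D$ sequences $S^{(i)}$ are independent and distributed as in \eqref{pittel}, and
\begin{equation}\label{kappa}
\kappa_D=\lim_{t\to\infty}e^tv(t)\in(0,\infty),\qquad v(t):=\vol\{x\in d\cdot\W:\ x_D\ge t\}.
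\end{equation}
In particular, the $D$ sides of the bounding box of the diagram are asymptotically independent Gumbel variables.

Two limitations should be stated. We prove \eqref{main2} for the Boltzmann distribution only, not for a prescribed number of cells. And for $D\ge4$ the constants $\omega_D$, $\kappa_D$ are defined through a free energy, for which we have no closed form.

Our approach to \eqref{main1} is variational, in the tradition of Cohn, Kenyon and Propp \cite{CKP} and Sheffield \cite{She}, from whom we take the idea of gluing nearly flat patches. The closest earlier result in high dimensions is Lammers's variational principle \cite{Lam} for stepped surfaces over a bounded domain with prescribed boundary values. Shlosman \cite{Shl} showed that the continuous optimization problem for partitions is solved by a Wulff construction. For dimers, the appearance of the free energy as a limit surface is known from Kenyon, Okounkov and Sheffield \cite{KOS}. We give a direct proof, which needs no strict convexity.

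A limit shape does not by itself yield \eqref{main2}. It describes distances of order $\be^{-1}$, whereas the beams end at distances of order $\be^{-1}\log\be^{-1}$. It also ignores thin sheets of cells along the walls of the orthant, which might outlast the visible part of an arm. Section 4 controls these sheets. A thin sheet is a small family of nested lower-dimensional diagrams, and we show by a pigeonhole argument that nesting them costs little entropy. Descending through the walls of all dimensions, we find that the arms narrow exponentially fast. In a narrow arm the discreteness of the heights hardly matters, and Section 5 exploits this to follow the arm to its tip.

Throughout, $c$ and $C$ denote positive constants that depend only on $D$, and $\one$ is the all-ones vector of the appropriate length.

\section{Free energy of stepped surfaces}

For $y\in\R^d$ put $\ph(y)=\max(0,-y_1,\dots,-y_d)$. This function is subadditive and positively homogeneous. Call a function $H$ on a subset of $\R^d$ {\it admissible\/} if
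\[
H(y)-H(y')\le\ph(y-y')\quad\text{for all }y,y'.
\]
Admissible functions are uniformly Lipschitz. A {\it height function\/} is an integer-valued admissible function on a subset of $\Z^d$. It extends to a height function on $\Z^d$ by the formula $\min_{y'}(H(y')+\ph(y-y'))$.

A nonempty proper up-set $\mathcal U\subset\Z^D$ is encoded by the height function
\[
H(y)=\min\{t\in\Z:\ (y,0)+t\one\in\mathcal U\}.
\]
Taking $\mathcal U=\N^D\setminus\La$, we obtain a bijection between diagrams and height functions on $\Z^d$ that equal $\ph$ outside a finite set. (Such a function satisfies $H\ge\ph$, since $H(y)\ge\ph(y')-\ph(y'-y)$ for all distant $y'$, and we may take $y'$ on a ray from $0$ through $y$.) Moreover
\begin{equation}\label{volume}
|\La|=\sum_{y\in\Z^d}\bigl(H(y)-\ph(y)\bigr).
\end{equation}

The increments
\[
\Delta_iH(y)=H(y)-H(y+e_i)\quad(i\le d),\qquad \Delta_DH(y)=1-H(y)+H(y+\one)
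\]
take the values $0$ and $1$. Let $\cH_\ell$ be the set of {\it patches}, i.e. height functions on $\{0,\dots,\ell\}^d$ with $H(0)=0$. For a patch put
\[
\nu_i(H)=\sum_{y\in\{0,\dots,\ell-1\}^d}\Delta_iH(y)\quad(i\le D),\qquad \nu(H)=(\nu_1(H),\dots,\nu_d(H)).
\]
Geometrically, $\nu_i$ counts the faces orthogonal to the $i$-th axis. Telescoping along the path $y,\,y+e_1,\,y+e_1+e_2,\dots,y+\one$ gives
\begin{equation}\label{faces}
\nu_1(H)+\dots+\nu_D(H)=\ell^d+O(\ell^{d-1}).
\end{equation}

A {\it block\/} is a cube $b=\ell v+[0,\ell]^d$, $v\in\Z^d$. The restriction of a height function $H$ to $b$ defines, after translation, a patch $H_b\in\cH_\ell$.

\begin{lemma}\label{free}
The limit
\[
F(x)=\lim_{\ell\to\infty}\ell^{-d}\log\sum_{H\in\cH_\ell}\exp\Bigl(-\sum_{i=1}^Dx_i\nu_i(H)\Bigr)
\]
exists, locally uniformly in $x\in\R^D$. Furthermore:

{\rm(a)} $F$ is convex and weakly decreasing in each variable, $F(x+t\one)=F(x)-t$, and $F(x)\ge-\min_ix_i$;

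{\rm(b)} $F(x)\le\exp(-\max_ix_i)$ for $x\in\R_+^D$;

{\rm(c)} for every integer $g\ge1$,
\[
(1+dg)F(x)\ge\log(1+g)-x_D-g(x_1+\dots+x_d).
\]
\end{lemma}

\begin{proof}
Let $F_\ell$ be the expression under the limit. A patch in $\cH_L$ is determined by its patches on the $\lfloor L/\ell\rfloor^d$ blocks in $[0,L]^d$, together with $O(\ell L^{d-1})$ further increments. Since the $\nu_i$ are additive over blocks, $F_L(x)\le F_\ell(x)+O_x(\ell/L)$. So the limit exists. The convergence is locally uniform because the $F_\ell$ are uniformly Lipschitz.

(a) Convexity and monotonicity hold for each $F_\ell$. The translation rule follows from \eqref{faces}. The lower bound comes from the patches $H=0$ and $H=-y_i$.

(b) For each $i\le D$, a patch is determined by its boundary values and by the $\ell^d$ increments $\Delta_iH(y)$. Hence, for $x\ge0$, the sum defining $F_\ell$ is at most $e^{o(\ell^d)}(1+e^{-x_i})^{\ell^d}$.

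(c) For any $\xi:\Z^d\to\{0,\dots,g\}$, the function $\pi(v)=\xi(v)-g\sum_iv_i$ is weakly decreasing. The up-set $\{(v,h):h\ge\pi(v)\}$ has height function
\[
H(y)=-\frac g{1+dg}\sum_iy_i+O_g(1).
\]
So $\ell^{-d}\nu_i\to g/(1+dg)$ for $i\le d$, and $\ell^{-d}\nu_D\to1/(1+dg)$. The values of $H$ on $\{0,\dots,\ell\}^d$ determine $\xi(v)$ whenever $v+g(\sum_iv_i)\one$ lies in this cube at distance more than $g$ from its boundary. This linear map has determinant $1+dg$, so there are $(1+o(1))\ell^d/(1+dg)$ such $v$. Each contributes a factor $1+g$ to the number of patches. The normalization $H(0)=0$ costs a bounded factor.
\end{proof}

Now define
\[
\W=\{x\in\R_+^D:\ F(x)>0\},\qquad f(a)=F(a,0)\quad(a\in\R^d).
\]
By (a), $f$ is convex and admissible, and $(a,0)+t\one\in\W$ iff $\ph(a)\le t<f(a)$. The point $(a,0)+\ph(a)\one$ lies in $\R_+^D$ and has a coordinate at least $\|a\|_\infty$. So (a) and (b) give
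\begin{equation}\label{omega}
0\le f(a)-\ph(a)\le e^{-\|a\|_\infty},\qquad \omega_D:=\vol\W=\int_{\R^d}(f-\ph)<\infty.
\end{equation}
By (c) with $g=\lceil e^{\tau+1}\rceil$, the section of $\W$ at $x_D=\tau$ contains the simplex $x_1+\dots+x_d<1/g$, of volume at least $ce^{-d\tau}$. Thus $\omega_D>0$, and the function $v$ in \eqref{kappa} satisfies
\begin{equation}\label{vlower}
v(t)\ge ce^{-t},\qquad t\ge0.
\end{equation}

The function $f$ is differentiable almost everywhere. At a point $a$ of differentiability put
\[
s(a)=-\nabla f(a),\qquad s_D(a)=1-\sum_{i\le d}s_i(a),\qquad\sigma(a)=f(a)+a\cdot s(a).
\]
By (a), $s_1,\dots,s_D\ge0$ and $F(x)\ge\sigma(a)-\sum_{i\le D}s_i(a)x_i$ for all $x$. Taking $x=te_i$ with $t\to\infty$, and using (b), we see that
\begin{equation}\label{interior}
\sigma(a)>0\quad\Longrightarrow\quad\min_{i\le D}s_i(a)>0.
\end{equation}

We need two tools to control the slopes of patches. First, $\|u\|_1$ is the maximum of $-\zeta\cdot u$ over $\zeta\in\{\pm1\}^d$. Hence, as $\ell\to\infty$,
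\begin{multline}\label{block}
\ell^{-d}\log\sum_{H\in\cH_\ell}\exp\bigl(-a\cdot\nu(H)+\theta\|\nu(H)-\ell^ds\|_1\bigr)\\
\le\max_\zeta\bigl[f(a+\theta\zeta)+\theta\zeta\cdot s\bigr]+o(1),
\end{multline}
uniformly for bounded $a$, $0\le\theta\le1$ and $s\in\R^d$. For $s=s(a)$ we write the maximum as $f(a)+\theta r_\theta(a)$. Then $0\le r_\theta(a)\le2d$, and $r_\theta(a)\to0$ as $\theta\to0$.

The second tool is a compactness statement.

\begin{lemma}\label{compact}
Let $g$ be a Lipschitz function on a cube $B$. Consider a sequence of triples $(H,R,\ell)$, with $H$ a height function and $\ell/R\to0$. Suppose that the step function equal to $\ell^{-d}\nu(H_b)$ on each $b/R\subset B$, and to $0$ elsewhere, tends to $-\nabla g$ in $L^1(B)$. Then the oscillation of $R^{-1}H(\lfloor Ra\rfloor)-g(a)$ on $B$ tends to $0$.
\end{lemma}

\begin{proof}
Up to additive constants, the rescaled functions have uniformly convergent subsequences, by the Arzel\`a--Ascoli theorem. Summation by parts against a smooth test function shows that the gradient of any limit is minus the weak limit of the step functions, that is, $\nabla g$.
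\end{proof}

\begin{lemma}\label{flat}
Let $f$ be differentiable at $a$, and let $\eps>0$. As $L\to\infty$, at least $\exp\bigl((\sigma(a)-o(1))L^d\bigr)$ patches $H\in\cH_L$ satisfy $|H(y)+s(a)\cdot y|\le\eps L$ for all $y$.
\end{lemma}

\begin{proof}
Give $H\in\cH_L$ the weight $e^{-a\cdot\nu(H)}$. The total weight is $\exp((f(a)+o(1))L^d)$. Fix $\delta>0$, and call $H$ good if
\[
\sum_{b\subset[0,L]^d}\|\nu(H_b)-\ell^ds(a)\|_1\le\delta L^d.
\]
Choose $\theta$ with $r_\theta(a)<\delta/3$, and then $\ell$ so large that the remainder in \eqref{block} is below $\theta\delta/3$. Summing over the blocks independently, we find that the patches that are not good have weight at most $\exp((f(a)-\theta\delta/3+o(1))L^d)$. So the good patches carry almost all the weight.

A good patch has weight at most $\exp((-a\cdot s(a)+\delta\|a\|_\infty+o(1))L^d)$. Hence there are at least $\exp((\sigma(a)-\delta\|a\|_\infty-o(1))L^d)$ of them. By Lemma \ref{compact} they all satisfy the required inequality, if $\delta$ and $\ell/L$ are small enough. Let $\delta\to0$.
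\end{proof}

\section{Enumeration and the limit shape}

Write $\omega=\omega_D$, and define $R$ by $n=\omega R^D$. Then \eqref{main1} says that $\log p_D(n)\sim D\omega R^d$. We prove this, and obtain the limit shape, in three steps.

\medskip
{\bf(1)} {\it Lower bound.} Fix $\eta>0$. The function $f_\eta=\max(\ph,f-\eta)$ is admissible. By \eqref{omega}, $u=f_\eta-\ph$ is positive exactly on a bounded open set $O$, and $\int u<\omega$. Since $\ph=a\cdot\nabla\ph$ almost everywhere, integration by parts gives
\[
\int_O\sigma=\int_O(\eta+u-a\cdot\nabla u)\ge D\int u.
\]

Let $0<\eps<1/4$. By \eqref{interior} there is $\mu>0$ such that the set
\[
G=\{a\in O:\ \sigma(a)>0,\ \min_{i\le D}s_i(a)\ge\mu\}
\]
has $\int_G\sigma\ge D\int u-\eps$. For $a\in G$ and $y\in\R^d$, with $x=(y,0)+\ph(y)\one$, we have
\begin{equation}\label{slack}
\ph(y)+s(a)\cdot y=\sum_{i\le D}s_i(a)x_i\ge\mu\|y\|_\infty.
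\end{equation}
Put $\delta=\mu\eps/6$. Apply Vitali's covering theorem to small cubes centered at those points of $G$ that are Lebesgue points of $\max(\sigma,0)$. We obtain finitely many disjoint closed cubes $B_j\subset O$, with centers $a_j\in G$ and sides $b_j\le\eps$, such that $f_\eta$ is within $\delta b_j$ of its tangent plane at $a_j$ throughout $B_j$, and
\[
\sum_jb_j^d\sigma(a_j)\ge D\int u-2\eps.
\]

Let $g(y)=Rf_\eta(y/R)$, with $R$ large. Inside $RB_j$ take a lattice cube $B_j'$ of side $(1-2\eps+o(1))b_jR$, at distance at least $\eps b_jR$ from the boundary. On $B_j'$ let $H$ be any patch supplied by Lemma \ref{flat} for the point $a_j$ and tolerance $\delta$. Add an integer constant, depending only on $j$ and $R$, so that $|H-g|\le3\delta b_jR$ on $B_j'$. Outside the cubes $RB_j$ let $H=\lfloor g\rfloor$.

This partially defined function is admissible. Indeed, it is admissible on each piece separately. A segment from $B_j'$ to another piece contains a subsegment in $RB_j$ of sup-length at least $\eps b_jR$. By \eqref{slack}, on this subsegment $g$ satisfies the admissibility inequality, in either direction, with at least
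\[
(\mu\eps-2\delta)b_jR=4\delta b_jR
\]
to spare. As $\ph$ is additive along a segment, this absorbs both the error on $B_j'$ and the rounding.

Extend $H$ to $\Z^d$. The extension equals $\ph$ outside $RO$, and by the Lipschitz property it is within $C\eps R$ of $g$ everywhere. So it encodes a diagram with at most $(\int u+C\eps\vol O+o(1))R^D$ cells. This is below $n$ if $\eps$ is small. Different choices of patches give different diagrams. Also $p_D$ is weakly increasing, as one sees by lengthening the beam on a fixed axis. Therefore
\[
\liminf_{n\to\infty}R^{-d}\log p_D(n)\ge(1-2\eps)^d\Bigl(D\int u-2\eps\Bigr).
\]
Letting $\eps\to0$ and then $\eta\to0$, we get
\begin{equation}\label{lower}
\log p_D(n)\ge(D\omega-o(1))R^d.
\end{equation}

\medskip
{\bf(2)} {\it Upper bound.} Fix integers $A\ge2$ and $\ell\ge1$, and put $m=\ell\lceil AR/\ell\rceil$. Let $|\La|=n$. A cell $(y,0)+t\one\in\N^D$ with $\|y\|_\infty>m$ has a coordinate exceeding $m$. So $\La$ is determined by $H(0)\in\{0,\dots,n\}$, by the patches $H_b$ for $b\subset[-m,m]^d$, and by the $D$ caps $\La\cap\{z_i\ge m\}$.

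A cap is described by its beam lengths $\pi$ over a base of at most $n/m$ cells. The function $\lceil\pi/A\rceil$ describes a diagram with at most $n/A+n/m$ cells, and it leaves at most $A^{n/m}$ choices for $\pi$. By \eqref{bpa}, for large $R$ there are at most $\exp(CA^{-1/2}R^d)$ choices for all the caps.

Next we turn the volume constraint into a local weight. For every $u:\Z\to\R_+$,
\[
\sum_{j=-m}^{m-1}j\bigl(u(j)-u(j+1)\bigr)=\sum_{|j|<m}u(j)-mu(-m)-(m-1)u(m)\le\sum_ju(j).
\]
Apply this to $H-\ph$ along each of the $d$ axes, and use \eqref{volume}:
\[
\sum_{y\in[-m,m)^d}\ \sum_{i\le d}y_i\bigl(\Delta_iH(y)-\Delta_i\ph(y)\bigr)\le dn.
\]
Here $\sum_iy_i\Delta_i\ph(y)=-\ph(y)$, except at $O_A(R^{d-1})$ sites. Divide by $R$, and replace $y/R$ on each block $b$ by a fixed point $a_b\in b/R$. Uniformly in $\La$, we obtain
\begin{equation}\label{calib}
1\le\exp\Bigl[R^d\Bigl(d\omega-\int_{[-A,A]^d}\ph+o(1)\Bigr)\Bigr]\prod_be^{-a_b\cdot\nu(H_b)}.
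\end{equation}

Let $s_b$ be the average of $s(a)$ over $b/R$. For $A_0\le A$ define
\[
\Dev(\La)=R^{-d}\sum_{b:\ b/R\subset[-A_0,A_0]^d}\|\nu(H_b)-\ell^ds_b\|_1.
\]
Multiply \eqref{calib} by $\exp(\theta R^d\Dev(\La))$, and sum independently over $H(0)$, the caps and the patches. Use \eqref{block} on every block, with $\theta=0$ on those that do not enter $\Dev$. The step function $s_b$ tends to $s$ in $L^1_{\rm loc}$, and $\int_{[-A,A]^d}(f-\ph)\le\omega$. Hence
\begin{multline}\label{upper}
\limsup_{n\to\infty}R^{-d}\log\sum_{|\La|=n}e^{\theta R^d\Dev(\La)}\\
\le D\omega+CA^{-1/2}+\theta\int_{[-A_0,A_0]^d}r_\theta+\eps(\ell,A),
\end{multline}
where $\eps(\ell,A)\to0$ as $\ell\to\infty$ with $A$ fixed. Take $\theta=0$, and let $\ell\to\infty$ and then $A\to\infty$. Together with \eqref{lower}, this proves

\begin{theorem}\label{enum}
For every $D\ge2$,
\[
\lim_{n\to\infty}\frac{\log p_D(n)}{n^{1-1/D}}=D\,\omega_D^{1/D}.
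\]
\end{theorem}

\medskip
{\bf(3)} {\it The shape.} Given $\eps>0$, there are $A_0$ and $\delta>0$ such that
\begin{equation}\label{devshape}
\ell/R\le\delta,\quad\Dev(\La)\le\delta\quad\Longrightarrow\quad\vol\bigl((R^{-1}\La)\,\triangle\,\W\bigr)\le\eps.
\end{equation}
To see this, take any sequence of diagrams satisfying the left side with $A_0\to\infty$ and $\delta\to0$. Since $0\le H(0)\le n^{1/D}$, Lemma \ref{compact} shows that, along a subsequence, the rescaled height functions converge locally uniformly to $f+\gamma$, with $\gamma$ constant. The function $f+\gamma-\ph$ is nonnegative, and by \eqref{volume} it is integrable. So $\gamma=0$, by \eqref{omega}. Every point of $\W$ is then eventually in $R^{-1}\La$. The two sets have equal volumes, so the volume of their symmetric difference tends to $0$. This proves \eqref{devshape}.

For these $A_0,\delta$, choose $\theta>0$ so that the integral in \eqref{upper} is below $\delta/4$. Then choose $A$, and finally $\ell$, so that the other two errors add up to less than $\theta\delta/4$. It follows that at most $\exp((D\omega-\theta\delta/2+o(1))R^d)$ diagrams have $\Dev(\La)>\delta$. Comparing with \eqref{lower}, we get the first part of

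\begin{theorem}\label{shape}
For every $\eps>0$ there is $c_\eps>0$ such that, for large $n$, the uniformly random diagram $\La$ with $n$ cells satisfies
\[
\pr\Bigl(\vol\bigl(((\omega_D/n)^{1/D}\La)\,\triangle\,\W\bigr)>\eps\Bigr)\le\exp\bigl(-c_\eps n^{1-1/D}\bigr).
\]
For the Boltzmann diagram, $\vol\bigl((\be\La)\,\triangle\,(d\cdot\W)\bigr)\to0$ in probability as $\be\to0$.
\end{theorem}

For the second part, note that $D\omega^{1/D}n^{d/D}-\be n$ has its unique maximum at $n=\omega(d/\be)^D$. So Theorem \ref{enum} implies that $\be^D|\La|\to d^D\omega$ in probability. Given its size, the Boltzmann diagram is uniform.

\medskip
{\bf Note.} For $D=2$ we have $F(x)=\log(e^{-x_1}+e^{-x_2})$, so $\W$ is bounded by the familiar curve $e^{-x_1}+e^{-x_2}=1$, and $\omega_2=\pi^2/6$. Wright's theorem gives $\omega_3=\zeta(3)/4$.

\section{Width of the arms of the random diagram}

From now on $\La$ is the Boltzmann diagram, and $N=1/\be$ is large. For a real point $z$, we write $z\in\La$ if $\lfloor z\rfloor\in\La$.

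More generally, let $Q\subset\N^D$, and suppose that the sum $Z_Q(\be)$ of $e^{-\be|\Xi|}$ over the finite down-sets $\Xi$ of the poset $Q$ is finite. These weights define the {\it Boltzmann down-set\/} of $Q$. We use two of its properties.

\smallskip
{\it Conditioning.} Let $\mathcal R$ be an up-set of $Q$. Given $\Xi\setminus\mathcal R$, the set $\Xi\cap\mathcal R$ is the Boltzmann down-set of $\mathcal R'$, the set of those cells of $\mathcal R$ whose predecessors in $Q\setminus\mathcal R$ all belong to $\Xi$. Here $\mathcal R'$ is a down-set of $\mathcal R$.

\smallskip
{\it Monotonicity.} If $Q'$ is a down-set of $Q$, then the Boltzmann down-set of $Q'$ is stochastically smaller than that of $Q$. Indeed, it is obtained by conditioning on the decreasing event $\Xi\subset Q'$. The weights are log-modular on a distributive lattice, so increasing functions are positively correlated by the FKG inequality \cite{FKG}. (An infinite $Q$ is exhausted by finite down-sets.)

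\smallskip
Define the sections of $\La$, their sizes, and the volumes of its caps by
\[
\La_h=\{x\in\N^d:(x,h)\in\La\},\qquad K(h)=|\La_h|,\qquad V(h)=\sum_{j\ge h}K(j).
\]
For a $d$-dimensional diagram $\la$ let $G_\la(\be)=\sum_\pi e^{-\be|\pi|}$, where $\pi$ ranges over the weakly decreasing functions $\la\to\N$, and $|\pi|=\sum_x\pi(x)$. Given $\La_h=\la$, the part of $\La$ above level $h$ is described by such a function, with law $e^{-\be|\pi|}/G_\la(\be)$, and $V(h+1)=|\pi|$.

\begin{lemma}\label{tail}
{\rm(a)} $\ex\,V(h)\le CN^De^{-\be h/3}$ for $h\ge0$.

{\rm(b)} $\pr\bigl((\rho N,\dots,\rho N,TN)\in\La\bigr)\le C\rho^{-d}e^{-T/3}$ for $\rho>0$, $T\ge1$.

{\rm(c)} If $D\ge3$, then $\ex\,K(0)\le CN^d$.
\end{lemma}

\begin{proof}
(a) By \eqref{bpa}, $\log Z_D(\be/2)\le CN^d$. So Jensen's inequality gives $\ex\,V(0)\le CN^D$. The map $\pi\mapsto\lfloor\pi/2\rfloor$ is at most $2^{|\la|}$-to-one, whence $G_\la(\be/2)\le2^{|\la|}G_\la(\be)$. By Jensen's inequality again,
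\[
\tfrac\be2\,\ex\,V(h+1)\le\ex\,K(h)=\ex\,V(h)-\ex\,V(h+1).
\]
Iterate, using $1+\be/2\ge e^{\be/3}$.

(b) The event forces $V(\lfloor TN\rfloor-\lfloor N\rfloor)\ge\rho^dN^D$. Apply Markov's inequality.

(c) Deleting the bottom layer and lowering the rest shows that $\pr(\La_0=\la)\le e^{-\be|\la|}$. Thus $\ex\,e^{\be K(0)/2}\le Z_d(\be/2)\le\exp(CN^{d-1})$, and Jensen's inequality applies.
\end{proof}

In the next two lemmas
\begin{equation}\label{range}
2\le m<D,\qquad N^{-1/2}\le\rho\le\rho_0,\qquad w=\lceil\rho^{-1/2}\rceil,
\end{equation}
where $\rho_0=\rho_0(D)$ is small. The first one produces a floor in dimension $m$ above which a layer of thickness $w$ already carries nearly all the free energy.

\begin{lemma}\label{tube}
There are an up-set $U\subset\N^m$ with finite complement, containing the point
\[
z_*=\bigl(\rho N,\dots,\rho N,\,7DN\log(1/\rho)\bigr),
\]
and a family $\mathcal T$ of finite down-sets of $U$, each disjoint from $U+we_m$, such that
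\[
Z_U(\be/2)\le\exp\bigl(\delta N^{m-1}\bigr)\sum_{\Gamma\in\mathcal T}e^{-\be|\Gamma|},\qquad\delta:=C\rho^{1/4}.
\]
\end{lemma}

\begin{proof}
Consider the $m$-dimensional diagrams that have at most $CN^m$ cells, lie in the cube of side $7DN\log N$, and do not contain $z_*$. By Lemma \ref{tail}, applied in dimension $m$ with parameter $\be/2$, they contribute at least half of $Z_m(\be/2)$.

Describe each of them by its beam lengths $\pi$ in direction $m$, and classify them by $\lfloor\pi/w\rfloor$. By \eqref{bpa}, the number of classes is at most
\[
\exp\bigl(C(N^m/w)^{1-1/m}\bigr)\le\exp\bigl(C\rho^{1/4}N^{m-1}\bigr).
\]
Take the class with the largest contribution. Let $\Omega$ be the diagram $w\lfloor\pi/w\rfloor$ common to its members, let $U=\N^m\setminus\Omega$, and let $\mathcal T$ consist of the members with $\Omega$ removed. Then $z_*\in U$, every $\Gamma\in\mathcal T$ misses $U+we_m$, and
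\[
Z_U(\be/2)\le e^{\be|\Omega|/2}Z_m(\be/2)\le2\exp\bigl(C\rho^{1/4}N^{m-1}\bigr)\sum_{\Gamma\in\mathcal T}e^{-\be|\Gamma|/2}.
\]
Finally, for $\Gamma\in\mathcal T$ we have $\be|\Gamma|\le\be w(CN\log N)^{m-1}\le\rho^{1/4}N^{m-1}$, by \eqref{range}.
\end{proof}

Translates of this layer can be stacked without interfering with each other. This lets us run an iteration of De Giorgi type in a thin slab. Put $\tau=1/(9D)$.

\begin{lemma}\label{slab}
Let $r=\lfloor\rho N\rfloor$ and $\eta=\exp(-\rho^{-\tau})$. Let $\Xi$ be the Boltzmann down-set of $\N^m\times\{0,\dots,r\}^{D-m}$. Then
\[
\pr\Bigl(\bigl(\underbrace{\rho^\tau N,\dots,\rho^\tau N}_{m-1},\ 8DN\log(1/\rho),\ \underbrace{\eta N,\dots,\eta N}_{D-m}\bigr)\in\Xi\Bigr)\le\eta.
\]
\end{lemma}

\begin{proof}
Write cells as $(z,y)$, with $z\in\N^m$. Take $U,\mathcal T,\delta$ from Lemma \ref{tube}, and put
\[
g(y)=1+w\sum_i(r-y_i),\qquad s_1=\lceil(4\delta)^{1/m}N\rceil,\qquad s=s_1+g(0).
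\]
Then $s\le C\rho^{1/(4D)}N$. Define
\[
U_j=U+js\one,\qquad Y_j=\{y:\ (z,y)\in\Xi\text{ for some }z\in U_j\}.
\]
We claim that
\begin{equation}\label{halve}
\ex|Y_{j+1}|\le\tfrac12\,\ex|Y_j|.
\end{equation}

The set $\mathcal R=\{(z,y):z\in U_j+g(y)e_m\}$ is an up-set of the slab, because $g$ is decreasing. Condition on $\Xi\setminus\mathcal R$. If $z$ is a minimal element of $U_j$, then $(z,y)\notin\mathcal R$, since $g\ge1$. It follows that $Y=Y_j$ is determined by the conditioning, and that
\[
\mathcal R'\subset Q:=\{(z,y)\in\mathcal R:\ y\in Y\}.
\]
So $\Xi\cap\mathcal R$ is conditionally dominated by the Boltzmann down-set of $Q$.

The poset $Q$ consists of $|Y|$ slices, each a translate of $U$. Ignoring the relations between different slices, we get
\[
Z_Q(\be/2)\le Z_U(\be/2)^{|Y|}.
\]
In the other direction, place in each slice the corresponding translate of an arbitrary member of $\mathcal T$. The result is a down-set of $Q$. Indeed, suppose that $(z',y')\le(z,y)$ in $Q$, with $y'\ne y$. Then $g(y')\ge g(y)+w$, so $z\in U_j+(g(y)+w)e_m$, and $(z,y)$ is not among the chosen cells. Therefore
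\[
Z_Q(\be)\ge\Bigl(\sum_{\Gamma\in\mathcal T}e^{-\be|\Gamma|}\Bigr)^{|Y|}.
\]
By Jensen's inequality and Lemma \ref{tube},
\[
\ex\bigl[\,|\Xi\cap\mathcal R|\ \big|\ \Xi\setminus\mathcal R\bigr]\le\frac2\be\log\frac{Z_Q(\be/2)}{Z_Q(\be)}\le2\delta N^m|Y_j|.
\]

If $y\in Y_{j+1}$, then $(z+s\one,y)\in\Xi$ for some $z\in U_j$. The cube $z+g(0)\one+\{0,\dots,s_1\}^m$ in the slice $y$ then lies in $\Xi\cap\mathcal R$. Hence $|\Xi\cap\mathcal R|\ge4\delta N^m|Y_{j+1}|$, and \eqref{halve} follows.

Take $J=\lceil\rho^{-1/(8D)}\rceil$. Then $\ex|Y_J|\le2^{-J}N^{D-m}$ and $Js\le C\rho^{1/(8D)}N$. For small $\rho_0$, the first $m$ coordinates of the point in the statement dominate $z_*+Js\one\in U_J$. So if this point is in $\Xi$, then $|Y_J|\ge(\eta N)^{D-m}$. This has probability at most $2^{-J}\eta^{-D}\le\eta$.
\end{proof}

We can now descend through the walls of the orthant.

\begin{lemma}\label{walls}
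There is $c>0$ such that, for $C\le t\le D\log N$,
\[
\pr\bigl((e^{-ct}N,\ e^{-10t}N,\dots,e^{-10t}N,\ tN)\in\La\bigr)\le e^{-ct}.
\]
\end{lemma}

\begin{proof}
Put $\rho=\exp(-t/(8D^2))$. Starting from $\rho_d=\rho$ and $\eta_d=0$, define for $j=d-1,\dots,1$
\[
\rho_j=2\rho_{j+1}^\tau,\qquad\eta_j=\eta_{j+1}+\exp(-\rho_{j+1}^{-\tau}).
\]
All the $\rho_j$ lie in $[N^{-1/2},\rho_0]$. With $T_j=8D(D-j)\log(1/\rho)$, let
\[
z^{(j)}=N\bigl(\underbrace{\rho_j,\dots,\rho_j}_j,\ \underbrace{\eta_j,\dots,\eta_j}_{d-j},\ T_j\bigr),\qquad P_j=\pr(z^{(j)}\in\La).
\]
By Lemma \ref{tail}(b), $P_d\le C\rho$.

For $1\le j<d$, let $o$ be the integer part of
\[
N\bigl(\underbrace{\rho_{j+1},\dots,\rho_{j+1}}_j,\ \underbrace{\eta_{j+1},\dots,\eta_{j+1}}_{d-j},\ T_{j+1}\bigr).
\]
Consider the orthant $\mathcal O=o+\N^D$ and the slab
\[
\mathcal S=\{z\in\mathcal O:\ z_i-o_i\le\lfloor\rho_{j+1}N\rfloor\text{ for }j<i\le d\}.
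\]
If $\La$ meets $\mathcal O\setminus\mathcal S$, then it contains one of $d-j$ points obtained by permuting the coordinates of $z^{(j+1)}$. By symmetry this has probability at most $dP_{j+1}$.

On the other hand, condition on $\La\setminus\mathcal O$ and on the event $\La\cap\mathcal O\subset\mathcal S$. Then $\La\cap\mathcal O$ is the Boltzmann down-set of a down-set of $\mathcal S$. By monotonicity we may apply Lemma \ref{slab}, with $m=j+1$ and $\rho_{j+1}$ in place of $\rho$. The point $\lfloor z^{(j)}\rfloor-o$ dominates the cell in that lemma, after the coordinates are reordered. Hence
\[
P_j\le dP_{j+1}+\exp(-\rho_{j+1}^{-\tau}).
\]
So $P_1\le C\rho$. For $t\ge C$ and a suitable $c$ we have $C\rho\le e^{-ct}$, $\rho_1\le e^{-ct}$, $\eta_1\le e^{-10t}$ and $T_1\le t$. The lemma follows.
\end{proof}

For a $d$-dimensional diagram $\la$, put
\[
M(\la)=\sum_{x\in\la}\bigl(1+\|x\|_1\bigr).
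\]
The ratio $M(\la)/|\la|$ measures the width of $\la$.

\begin{corollary}\label{narrow}
There is $c_0\in(0,1/(4D)]$ with the following property. For every integer $t_0\ge C$, with probability at least $1-Ce^{-c_0t_0}$,
\begin{equation}\label{width}
\be M(\La_h)\le C\bigl(e^{-c_0\be h}K(h)+e^{-3\be h}N^d\bigr)
\end{equation}
for all $h$ such that $t_0\le\be h\le D\log N$.
\end{corollary}

\begin{proof}
Let $c_0=\min(c,1/(4D))$, with $c$ from Lemma \ref{walls}. Fix an integer $t\in[t_0,D\log N]$. Let $B_t$ be the set of cells of $\La_{\lfloor tN\rfloor}$ that have a coordinate smaller than $\lfloor e^{-10t}N\rfloor$; for $D=2$ let $B_t=\emptyset$. By Lemma \ref{walls} and symmetry, with probability at least $1-de^{-c_0t}$,
\[
\La_{\lfloor tN\rfloor}\subset[0,e^{-c_0t}N]^d\cup B_t.
\]

Every cell of $\La_{\lfloor tN\rfloor}$ lies on a vertical beam of at least $N$ cells. Every section $\La\cap\{z_i=a\}$ is no larger than $\La\cap\{z_i=0\}$. So parts (c) and (a) of Lemma \ref{tail}, used in all directions, give
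\[
\ex|B_t|\le Ce^{-10t}N^d,\qquad
\ex\sum_{x\in B_t}(1+\|x\|_1)^2\le\frac1N\,\ex\sum_{z\in\La}(1+\|z\|_1)^2\le CN^{D+1}.
\]
By the Cauchy--Schwarz inequality, $\ex\sum_{x\in B_t}(1+\|x\|_1)\le Ce^{-5t}N^D$. So this sum is at most $e^{-3t}N^D$ with probability at least $1-Ce^{-2t}$.

When both events occur, we have for every $h\ge tN$
\[
M(\La_h)\le(1+de^{-c_0t}N)K(h)+e^{-3t}N^D.
\]
Since $e^{-c_0t}N\ge1$, this gives \eqref{width} for $t\le\be h\le t+1$. Sum the failure probabilities over $t$.
\end{proof}

\section{Joint distribution of the $k$ longest beams in the $D$ directions}

We compare integer heights over a section with real heights. Let $\la$ be a $d$-dimensional diagram with $K$ cells, and write $M=M(\la)$. Let $\pi$ have the law $e^{-\be|\pi|}/G_\la(\be)$. Let $X$ be a random weakly decreasing function $\la\to\R_+$, with density proportional to $e^{-\be|X|}$.

Up to a null set, the cone of such functions is a union of congruent chambers, one for each linear extension of $\la$; cf. Stanley \cite{Sta}. Consequently, {\it the ordered values of $X$ are distributed as the ordered values of $K$ independent exponentials with mean $N$}, whatever the shape of $\la$.

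\begin{lemma}\label{cont}
The total variation distance between the laws of $\pi$ and $\lfloor X\rfloor$ is at most $\be M$. Also, for $|\theta|\le1/2$,
\[
\ex\exp\bigl(\theta(\be|\pi|-K)\bigr)\le\exp\bigl(\theta^2K+2\be M\bigr).
\]
\end{lemma}

\begin{proof}
By homogeneity, the integral of $e^{-\be|X|}$ over the cone equals $\gamma\be^{-K}$, where $\gamma$ depends only on $\la$. We claim that, for all $\be>0$,
\begin{equation}\label{sandwich}
\gamma\be^{-K}\le G_\la(\be)\le e^{\be M}\gamma\be^{-K}.
\end{equation}
The first inequality holds because the unit cubes $\pi+[0,1)^\la$ cover the cone. For the second, let $A(x)$ be the number of cells of $\la$ of the form $x+je_i$, with $j\ge1$ and $i\le d$. Then $A$ is strictly decreasing on $\la$, and $\sum_xA(x)=\sum_x\|x\|_1$. So the disjoint cubes $\pi+A+[0,1)^\la$ lie in the cone, and $|X|\le|\pi|+M$ on each of them. This proves \eqref{sandwich}.

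For every value $\pi_0$ we now have
\[
\pr(\lfloor X\rfloor=\pi_0)\le\frac{e^{-\be|\pi_0|}}{\gamma\be^{-K}}\le e^{\be M}\,\pr(\pi=\pi_0),
\]
so the distance is at most $1-e^{-\be M}$. Next, by \eqref{sandwich},
\[
\ex\,e^{\theta\be|\pi|}=\frac{G_\la((1-\theta)\be)}{G_\la(\be)}\le(1-\theta)^{-K}e^{2\be M}.
\]
It remains to use $-\log(1-\theta)\le\theta+\theta^2$.
\end{proof}

We follow the arm up to the level
\[
h_1=\lfloor(d-\tfrac13)N\log N\rfloor,
\]
where its section will turn out to have order $N^{1/3}$ cells.

\medskip
{\bf(1)} {\it A recurrence for the caps.} Fix a large integer $t_0$. Put $h_0=\lceil t_0N\rceil$ and $\theta_h=e^{-c_0\be h/2}$. For $h_0\le h\le h_1$, apply Lemma \ref{cont} conditionally on $\La_h$, with $\theta=\pm\theta_h$. By Markov's inequality, with probability at least $1-2N^{-2}$,
\begin{equation}\label{conc}
|\be V(h+1)-K(h)|\le\theta_hK(h)+\frac{2\be M(\La_h)+2\log N}{\theta_h}.
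\end{equation}
There are $O(N\log N)$ values of $h$. So \eqref{conc} and \eqref{width} hold for all of them with probability at least $1-Ce^{-c_0t_0}-o(1)$. We work on this event.

In our range $\theta_h^{-2}\le N^{1/4}$ and $N^de^{-\be h}\ge N^{1/3}$. Hence the right side of \eqref{conc} is $O\bigl(\theta_h(K(h)+N^de^{-\be h})\bigr)$. Introduce
\[
u_h=e^{\be h}\be^DV(h).
\]
As $\theta_h$ is small, we can solve for $K(h)$:
\begin{equation}\label{Kh}
e^{\be h}\be^dK(h)=e^{-\be}u_{h+1}+O\bigl(\theta_h(1+u_{h+1})\bigr).
\end{equation}
Now use $V(h)=V(h+1)+K(h)$, together with $e^{-\be}(1+\be)=1+O(\be^2)$ and $\be\le\theta_h$. We get
\[
u_h=u_{h+1}+O\bigl(\be\theta_h(1+u_{h+1})\bigr).
\]
The errors $\be\theta_h$ are summable uniformly in $N$, which is the purpose of Section 4. Therefore
\begin{equation}\label{stable}
\bigl|\log(1+u_h)-\log(1+u_{h_0})\bigr|\le Ce^{-c_0t_0/2},\qquad h_0\le h\le h_1+1.
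\end{equation}

\medskip
{\bf(2)} {\it The constant.} By Theorem \ref{shape}, $u_{\lceil tN\rceil}\to e^tv(t)$ in probability for every fixed $t$. So \eqref{stable} implies the deterministic inequality
\[
\bigl|\log(1+e^tv(t))-\log(1+e^{t_0}v(t_0))\bigr|\le Ce^{-c_0t_0/2},\qquad t\ge t_0.
\]
Thus the limit $\kappa_D$ in \eqref{kappa} exists and is finite. It is positive by \eqref{vlower}.

Let $N\to\infty$ and then $t_0\to\infty$ in \eqref{stable}. We find that $u_{h_1+1}\to\kappa_D$ in probability. By \eqref{Kh},
\begin{equation}\label{tip}
\frac{K(h_1)}{N^de^{-\be h_1}}\longrightarrow\kappa_D\quad\text{in probability},\qquad N^de^{-\be h_1}\sim N^{1/3}.
\end{equation}
By symmetry, the same holds for the section at level $h_1$ in each of the $D$ directions.

\medskip
{\bf(3)} {\it The tips.} Let $\La^\circ=\La\cap\{0,\dots,h_1\}^D$. Let $\la^{(i)}$ be its section at $z_i=h_1$, and $K_i=|\la^{(i)}|$. A section of $\La$ with fewer than $h_1$ cells lies inside this cube. So, by \eqref{tip}, with probability $1-o(1)$ we have
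\[
K_i=(\kappa_D+o(1))N^de^{-\be h_1},\qquad i\le D.
\]
Condition on such a $\La^\circ$. No cell of $\La^\circ$ has two coordinates equal to $h_1$, so no cell of $\La$ has two coordinates at least $h_1$. The rest of $\La$ therefore consists of $D$ conditionally {\it independent\/} parts. The $i$-th part is a weakly decreasing function $\pi^{(i)}$ on $\la^{(i)}$, with weight $e^{-\be|\pi^{(i)}|}$. The $K_i$ longest beams in direction $i$ have lengths $h_1+1+\pi^{(i)}(x)$, $x\in\la^{(i)}$.

Every $x\in\la^{(i)}$ has $1+\|x\|_1\le K_i$. Hence $\be M(\la^{(i)})\le\be K_i^2=O(N^{-1/3})$. By Lemma \ref{cont}, up to an error $o(1)$ in total variation, jointly for all $i$ and $j\le k$,
\[
\be L^{(i)}_j=\be h_1+\xi^{(i)}_j+O(\be).
\]
Here $\xi^{(i)}_1\ge\xi^{(i)}_2\ge\cdots$ are the ordered values of $K_i$ independent exponentials with mean $1$, and the $D$ samples are independent.

The variables $\exp(-\xi^{(i)}_j)$ are the smallest order statistics of $K_i$ uniform variables on $[0,1]$. So $K_i\exp(-\xi^{(i)}_j)$, $j\le k$, converge jointly in distribution to $S^{(i)}_j$, $j\le k$. Finally,
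\[
\be h_1+\log K_i=\log(\kappa_DN^d)+o(1).
\]
We have proved

\begin{theorem}\label{extreme}
For every $D\ge2$, the limit $\kappa_D$ in \eqref{kappa} exists and lies in $(0,\infty)$. Let $\La$ be the $D$-dimensional Boltzmann diagram. For every fixed $k$, as $\be\to0$,
\[
\left(\be L^{(i)}_j-\log\frac{\kappa_D}{\be^{D-1}}\right)_{i\le D,\ j\le k}
\Longrightarrow\ \Bigl(-\log\sum_{l=1}^j\mathcal E^{(i)}_l\Bigr)_{i\le D,\ j\le k},
\]
where the $\mathcal E^{(i)}_l$ are independent exponentials with mean $1$. In particular, for all real $x_1,\dots,x_D$,
\[
\pr\Bigl(\be L^{(i)}_1\le\log\frac{\kappa_D}{\be^{D-1}}+x_i\ \text{ for all }i\le D\Bigr)\longrightarrow\prod_{i=1}^D\exp\bigl(-e^{-x_i}\bigr).
\]
\end{theorem}

\medskip
{\bf Note.} For $D=2$ we have $v(t)=-\int_t^\infty\log(1-e^{-x})\,dx$, so $\kappa_2=1$, in agreement with \eqref{pittel}. For $D=3$, MacMahon's formula gives
\[
\pr\bigl(L^{(1)}_1\le h\bigr)=\prod_{j>h}(1-e^{-\be j})^{j-h},
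\]
which confirms the Gumbel law, with $\kappa_3=1$. We do not know whether $\kappa_D=1$ for any $D\ge4$.

\end{document}
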